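\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\area}{\operatorname{area}}\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}
\title{Zero area of Fibonacci-like Julia sets of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the real polynomial $z^\ell+c$ with cutting times $S_k=S_{k-1}+S_{k-d}$ has a Julia set of zero area, for every sufficiently large $d$ and every even degree $\ell\ge Cd\log d$. For large $\ell$ the same polynomial has a wild attractor on the real line. The proof uses no computer. It does not cover the classical Fibonacci case $d=2$.
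\end{abstract}

\tableofcontents

\section{Introduction}

A real unimodal map is \emph{Fibonacci-like of order $d\ge2$} if its kneading map is $k\mapsto\max(k-d,0)$. Equivalently, its cutting times are
\begin{equation}\label{eq:S}
S_n=1\quad(1-d\le n\le0),\qquad S_n=S_{n-1}+S_{n-d}\quad(n\ge1).
\end{equation}
The Fibonacci map is the case $d=2$. For every even $\ell$ the family $z^\ell+c$, $c\in\R$, contains such a map, which we denote by $P_{d,\ell}$. It is not renormalizable, its cycles are repelling, and $\omega(0)$ is a minimal Cantor set.

On the real line, a high degree makes $\omega(0)$ attract almost every point of the invariant interval. This was proved by Bruin, Keller, Nowicki and van Strien for $d=2$ \cite{BKNS}, and by Bruin for all $d$ \cite{Bruin}. The proofs model the depth of an orbit in the critical nest by a random walk with an inward drift. Nowicki and van Strien \cite{NS} proposed that the same mechanism gives Julia sets of positive area in high degree. Buff found a gap in their argument, but the expectation has remained; see \cite{ALArea,Zhang}.

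The available zero-area theorems for these maps concern low degrees. Lyubich's theorem \cite{Lyubich} covers $\ell=2$. Zhang \cite{Zhang} recently treated the quartic Fibonacci map with computer assistance, following the methods of Avila--Lyubich \cite{ALDim} and Dudko--Sutherland \cite{DS}. For Feigenbaum maps, Levin and \'Swi\k{a}tek \cite{LS} showed that the drift has a finite limit as $\ell\to\infty$, without determining its sign. To our knowledge, the area question in high degree was open for every order $d$. We answer it for all but finitely many orders.

\begin{theorem}[Zero area in high degree]\label{thm:main}
There are constants $d_0$ and $C$ such that
\[
\area J(P_{d,\ell})=0
\]
for every $d\ge d_0$ and every even $\ell\ge Cd\log d$.
\end{theorem}

Together with Bruin's theorem, this shows that the real and complex walks drift in opposite directions.

\begin{corollary}
Let $d\ge d_0$. For all sufficiently large even $\ell$, almost every point of the invariant interval of $P_{d,\ell}$ is attracted to the Cantor set $\omega(0)$, while almost every point of the plane escapes to infinity.
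\end{corollary}

The constant $d_0$ comes from a compactness argument and is not explicit. In particular, the theorem does not decide the case $d=2$ considered in \cite{NS}.

Theorem~\ref{thm:main} does not rest on decay of geometry. For fixed $d$, the scaling factor between consecutive levels of the nest tends to one as $\ell\to\infty$. The mean inward jump of the walk is then unbounded, and it has to be cancelled against the outward jumps.

The proof has two ingredients. First, we observe an orbit only at certain \emph{fresh} times. At these times the pushforward of area has a density $\sum|g'|^2$, where each $g$ is univalent on a large rectangle in logarithmic coordinates. Zero area then follows from one inequality,
\[
\int W\,|g'|^2\,dA\ge|g'(0)|^2\qquad\text{for all univalent }g,
\]
where $W$ measures the outward displacement up to the next fresh time (Theorem~\ref{thm:criterion}). No invariant density has to be computed.

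Second, we prove this inequality in the limit, where $W$ is expressed through the Fatou coordinate of $y\mapsto e^{1-y}$. The merging of three periodic points contributes $-12\pi$. A Hardy-type inequality on the two attracting petals, combined with Koebe's growth theorem, shows that the remainder is at least
\[
16\pi\Bigl(\sqrt2\,\bigl(1-e^{(1-e)/2}\bigr)^2+2\bigl(1-e^{-1/2}\bigr)^2\Bigr)>12.44\,\pi .
\]

\begin{remark}[Related results and sources]
Julia sets of positive area were constructed by Buff--Ch\'eritat \cite{BC} and Avila--Lyubich \cite{ALArea}; their examples are non-real quadratic polynomials. The self-similar maps used below are Epstein's \cite{E}, and their use for Fibonacci dynamics is due to Buff \cite{Buff}. The drift viewpoint and the role of an almost parabolic fixed point come from \cite{BKNS,NS,LS}. Lemma~\ref{lem:branches} is analogous to Zhang's continuation of inverse branches to a slit plane \cite{Zhang}. Lemma~\ref{lem:u} uses the familiar device of a rational $1$-form with prescribed residues at the merging fixed points; compare \cite{BE}.
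\end{remark}

Part~I constructs a self-similar model and proves the zero-area criterion. Part~II verifies the criterion and transfers the result to $P_{d,\ell}$.

\part*{Part I. Analytic criterion}
\addcontentsline{toc}{part}{Part I. Analytic criterion}

\section{Preliminaries: canonical solutions and their limit}

We start from the equation $q(z)=-\lambda^{-1}q(q(\lambda^{\nu}z))$, $q(0)=1$, which Epstein solved for $0<\nu\le1$ and critical order $\ell>1/\nu$. We need the case $\nu=1/d$, written for the function $\iota$ defined by $q(z)=\iota^{-1}(z^\ell)$. Put $\R_-=(-\infty,0]$.

\begin{theorem}[Epstein \cite{E}; see also {\cite[Section 3.3]{Buff}}]
For even $\ell>d$ there are $\lambda\in(0,1)$ and a real-symmetric univalent function $\iota$ on
\[
\Delta=\C\setminus\bigl((-\infty,-\lambda^{-1}]\cup[\lambda^{-2},\infty)\bigr)
\]
which maps the upper half-plane into the lower one and satisfies
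\[
\iota(1)=0,\qquad\iota(-\lambda)=1,\qquad
\iota(u)=\tau\,\iota\bigl(\iota(-\lambda u)^{1/\ell}\bigr),\qquad\tau=\lambda^{-\ell/d}.
\]
\end{theorem}

Fix such a solution and set
\begin{gather*}
L=\log\tau,\qquad\eps=\log(1/\lambda)=dL/\ell,\qquad\rho=\iota(0)^{1/\ell},\\
Y=\iota/\iota(0),\qquad E=Y(\Delta),\qquad H=Y^{-1},\\
G(y)=\bigl(H(y/\tau)/\rho\bigr)^\ell,\qquad g_0(y)=\tau Y(\rho y^{1/\ell}).
\end{gather*}
Thus $g_0$ is the principal inverse branch of $G$. The functional equation reads $g_0(Y(-\lambda u))=Y(u)$. It gives
\begin{equation}\label{eq:basic}
\begin{gathered}
g_0(E\setminus\R_-)=E,\qquad H\circ G=-\lambda H\ \text{ on }E,\\
G(1)=1,\qquad G'(1)=-\lambda,\qquad1<G(0)=\rho^{-\ell}<\tau.
\end{gathered}
\end{equation}
The last inequality holds because $G(0)=Y(-\lambda)$, while $Y(u)$ increases to $\tau$ as $u$ decreases to $-1/\lambda$. We shall also use the Schwarz lemma in the following form: $Y$ maps a disk with real diameter $I\subset\Delta$ into the disk with diameter $Y(I)$.

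\begin{lemma}\label{lem:lambda}
For each $\lambda_0<1$ there is $C$ such that $\lambda>\lambda_0$ whenever $d\ge2$ and $\ell\ge Cd\log d$.
\end{lemma}
\begin{proof}
Suppose $\lambda\le\lambda_0$ and $\ell\ge2d$. Then $Y$ is univalent on $|u|<1/\lambda_0$, with $Y(0)=1$ and $Y(1)=0$. Koebe's theorem gives $|Y'|\ge c(\lambda_0)>0$ on $[0,1]$. We have $\rho>\lambda$ by \eqref{eq:basic}, and $g_0'(1)=-1/\lambda$. Hence
\[
\ell=\lambda\tau\rho\,|Y'(\rho)|\ge c\lambda^{2-\ell/d}\ge c\lambda_0^{2-\ell/d}.
\]
Thus $\ell\le C'd\log\ell$, which is false for $\ell\ge Cd\log d$ if $C$ is large.
\end{proof}

\paragraph{Standing convention.}
By Lemma~\ref{lem:lambda}, it is enough to prove the following: along any sequence of solutions with
\[
d\to\infty,\qquad\lambda\to1,
\]
the set $J(P_{d,\ell})$ eventually has zero area. We fix such a sequence and suppress its index. Limits refer to this sequence, and all assertions concern its sufficiently late terms. Constants do not depend on the term, except in the proof of Theorem~\ref{thm:criterion}.

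Define
\[
R=\{|y|<2L\},\qquad A=\{2L/\tau<|y|<2L\},\qquad R^*=g_0(A\setminus\R_-).
\]

\begin{lemma}\label{lem:limit}
We have $L\to\infty$. Uniformly on $R$,
\[
G(y)=\exp\bigl((1-y)(1+o(1))\bigr),
\]
and $g_0(y)=1-(1+o(1))\log y$ uniformly for $|\log y|\le2L$. In particular $R^*\subset R$.
\end{lemma}
\begin{proof}
The function $k(m)=\tau Y(\rho(1-m/\ell))$ is univalent on $|m|<dL$, with $k(0)=1$ and $k'(0)=1/\lambda$. Since $d\to\infty$, Koebe's theorem gives
\[
k(m)=1+m(1+o(1))\qquad(|m|\le10L).
\]
Now $k(-\sigma)=0$ for $\sigma=\ell(1/\rho-1)$, and $\sigma\le2L$ by \eqref{eq:basic}, since $L/\ell=\eps/d\to0$. Therefore $\sigma\to1$, so $L\ge1/3$ and $dL\to\infty$. It follows that $k(m)\to1+m$ locally uniformly in $\C$. As $k$ increases on $[0,\ell]$ and $k(\ell)=\tau$, we get $\tau\to\infty$. The formulas follow from $G(k(m))=(1-m/\ell)^\ell$ and $L/\ell\to0$. Finally, $|\log y|\le L+\pi$ on $A\setminus\R_-$.
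\end{proof}

\section{The almost parabolic fixed point}

\subsection{The limit map}

By Lemma~\ref{lem:limit}, $G$ converges to $G_\infty(y)=e^{1-y}$. This map has a parabolic fixed point at $1$, which attracts $[0,\infty)$, and
\[
G_\infty^2(1+t)=1+t-t^3/6+O(t^4).
\]
Let $\cB$ be the set of points whose $G_\infty$-orbit stays in $|\im y|<\pi$ and tends to $1$ without landing there. Normalize the attracting Fatou coordinate on $\cB$ by $\Phi\circ G_\infty=\Phi+1$ and $\Phi(0)=0$. Then $\Phi(y)\to-1$ as $y\to+\infty$.

Let $\psi_-$ and $\psi_+$ be the inverses of $\Phi$ on the petals to the left and right of $1$. The relation $\psi_\mp(x)=1-\log\psi_\pm(x+1)$ extends them to univalent maps
\[
\psi_-:\C\setminus(-\infty,0]\to\cB\setminus\R_-,\qquad
\psi_+:\C\setminus(-\infty,-1]\to\cB\setminus\R_- .
\]
Indeed, $1-\log y$ exchanges the two half-planes, and the only obstruction on the real line is the value $\psi_-(0)=0$. The two images are disjoint and cover $\cB\setminus\R$. Following the orbit of $0$, we find
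\begin{equation}\label{eq:values}
\psi_+(1)=e,\qquad\psi_-(2)=e^{1-e}.
\end{equation}
The standard expansion $\Phi(1+t)=6t^{-2}+O(t^{-1})$ holds where $\Phi$ is far from $\R_-$; see \cite{Sh}. For $a\in\R$ and $b>0$ it gives
\begin{equation}\label{eq:asymp}
\psi_\pm(\zeta^2-a)=1\pm\sqrt6/\zeta+O(|\zeta|^{-2})\qquad(\zeta\to\infty,\ \re\zeta\ge b).
\end{equation}

\subsection{An approximate Abel function}

Put $f(t)=G^2(1+t)-1$. Near $0$ write $f(t)-t=p(t)v(t)$, where $p(t)=t(t^2+\beta t+\gamma)$ and $v$ does not vanish. Then $v(0)\to-1/6$. Since $f'(0)=\lambda^2$ and $f''(0)=O(\eps)$,
\[
\gamma=(12+o(1))\eps,\qquad\beta=O(\eps).
\]
Thus $f$ has fixed points $t_0=0$ and $t_\pm$, the latter non-real and conjugate. The points $1+t_\pm$ form a cycle of $G$, so the multipliers $m_j=f'(t_j)$ are real, with $m_+=m_-$. Define
\[
u(t)=\sum_{j\in\{0,+,-\}}\frac{2}{\log m_j}\log|t-t_j| .
\]

\begin{lemma}\label{lem:u}
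There is $\delta_0>0$ for which the following hold on $|t|<2\delta_0$.
\begin{enumerate}
\item[(a)] Locally uniformly off $0$, the function $u$ converges to a function
\[
u_\infty=\re(6t^{-2}+b_1t^{-1})+b_0\log|t|,\qquad b_0,b_1\in\R.
\]
\item[(b)] We have $u\circ f\ge u+1$ on $|t|<\delta_0$. If $t\ne t_0,t_\pm$ and the points $t,\dots,f^{j-1}(t)$ lie in $|t|<\delta\le\delta_0$, then $u(f^j(t))=u(t)+2j+O(\delta)$.
\item[(c)] If smooth functions $F$ converge smoothly to $F_\infty$, then
\[
\lim\int_{|t|<\delta}uF\,dA=6\pi F_\infty(0)+O(\delta).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The function $u$ is the real part of a primitive of
\[
\eta=\sum_j\frac{2\,dt}{(t-t_j)\log m_j}=\frac{N(t)}{p(t)}\,dt .
\]
Here $N$ is the polynomial of degree at most two which interpolates the holomorphic function $2(f'-1)/(v\log f')$ at the three roots of $p$. This function converges, so $N$ converges, and $N(0)\to-12$. This proves (a). It also shows that the sum $b$ of the residues of $\eta$ converges, and
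\begin{equation}\label{eq:u}
u=\frac1{2\eps}\log\Bigl|1+\frac{\beta t+\gamma}{t^2}\Bigr|+\frac b2\log|t^2+\beta t+\gamma|.
\end{equation}

The integral of $\eta$ along the segment $[t,f(t)]$ equals
\[
v(t)\int_0^1N(t+xpv)\,\frac{p(t)}{p(t+xpv)}\,dx .
\]
The quotient of the two values of $p$ is close to $1$. Hence this expression is holomorphic and uniformly bounded near $0$. It equals $2$ at the roots of $p$, so
\[
u\circ f=u+2+O(|p|).
\]
Next, \eqref{eq:u} gives $|u|\le C|p|^{-2/3}$. For $|t|\ge C\sqrt\eps$ this follows from $|u|\le C|t|^{-2}$. For smaller $t$, rescale by $\sqrt\eps$ and use that $u$ has only logarithmic singularities. Thus $|p|\le C\min(\delta^3,|u|^{-3/2})$ along the orbit in (b). As $u$ increases by at least $1$ at each step, the errors sum to $O(\delta)$.

For (c), let $F$ first be a test function, and let $\mathcal P$ be its logarithmic potential, so that $\nabla^2\mathcal P=F$. Write $t=x+iy$. The first term of \eqref{eq:u}, integrated against $F$, gives
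\[
\frac\pi\eps\bigl(\mathcal P(t_+)+\mathcal P(t_-)-2\mathcal P(0)\bigr)
=12\pi\mathcal P_{yy}(0)-\frac{\pi\beta}{\eps}\mathcal P_x(0)+o(1).
\]
The term with $\mathcal P_x$ corresponds to the integrable function $\re(b_1/t)$. On the other hand,
\[
\mathrm{p.v.}\!\int\re(6t^{-2})F\,dA=6\pi(\mathcal P_{yy}-\mathcal P_{xx})(0).
\]
The difference of the second-order terms is $6\pi F(0)$. Hence $u$ converges, as a distribution, to $\mathrm{p.v.}\,u_\infty$ plus a point mass $6\pi$ at $0$. Away from $0$ we may use (a). Finally, the principal value of $\int_{|t|<\delta}u_\infty F_\infty\,dA$ is $O(\delta)$.
\end{proof}

\subsection{The linearizing coordinate}

On $E$ put $\varphi=-\eps^{-1}\log|H|$. Then $\varphi\circ G=\varphi+1$ and $\varphi(0)=0$. Let $\cN$ be the set of points whose $G$-orbit stays in $R^*$ and tends to $1$. Such a point is obtained by applying an iterate of $g_0$ to a point near $1$. Hence $\cN\subset E$ by \eqref{eq:basic}.

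\begin{lemma}\label{lem:phi}
\begin{enumerate}
\item[(a)] Every compact subset of $\cB$ is eventually contained in $\cN$, and $\varphi\to\re\Phi$ uniformly on it. Moreover $R/\tau\subset\cN$, and $0.1<|G^j(y)|<3$ for $y\in R/\tau$ and $j\ge1$.
\item[(b)] If the $f$-orbit of $t\ne t_0,t_\pm$ stays in $|t|<\delta_0$, then $1+t\in\cN$ and $\varphi(1+t)=u(t)+O(1)$.
\item[(c)] For each $\delta>0$ we have $\varphi\le C_\delta$ on $E\cap\{|y-1|\ge\delta\}$.
\item[(d)] There are a fixed number $M>4$ and a fixed closed disk $B\subset\{\re y>0\}$ such that $H(M-1)<-\lambda^{-1/4}$ and $\varphi\le3/4$ on $E\setminus B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\varphi(1+t)-u(t)$ is continuous at $0$; call its value there $c$. Suppose that an $f$-orbit other than $t_\pm$ stays in $|t|<\delta$. By Lemma~\ref{lem:u}(b), $u\to+\infty$ along it, so it tends to $0$, and
\[
\varphi(1+t)=u(t)+c+O(\delta).
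\]
An orbit does stay in this disk once $u(t)$ exceeds the supremum of $u$ on $\delta/2\le|t|\le\delta$. Any compact subset of $\cB$ reaches this situation after a fixed number of iterates of $G_\infty^2$, and hence also of $G^2$. For $y$ in such a set and a suitable $j$, therefore, $y\in\cN$ and
\[
\varphi(y)=u(G^{2j}(y)-1)-2j+c+O(\delta).
\]
Taking $y=0$ shows that $c$ converges. On each petal, $u_\infty$ is the real part of the asymptotic expansion of a Fatou coordinate. Thus $\varphi$ converges to $\re\Phi$ plus a constant on each petal. Both constants vanish, because $\varphi(0)=0$ and $\varphi\circ G=\varphi+1$. The set $R/\tau$ shrinks to $0$, whose further $G_\infty$-iterates lie in $[e^{1-e},e]$. This proves (a) and (b).

We have $Y((-\lambda)^j)=G^j(0)$. By the Schwarz lemma, $\varphi\le j+1$ outside the disk with diameter $[G^j(0),G^{j+1}(0)]$. For large $j$ this disk lies in $|y-1|<\delta$, which gives (c).

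Choose $y_-\in(0,1)$ with $\Phi(y_-)<1/2$, and $M>4$ with $\Phi(M-1)<-1/2$. By (a), $H(y_-)>\lambda^{3/4}$ and $H(M-1)<-\lambda^{-1/4}$. Take $B$ to be the disk with diameter $[y_-,M]$ and apply the Schwarz lemma again.
\end{proof}

\section{The physical map and its fresh inverse branches}

\subsection{The map and its iterates}

We work in the variable $w=z^\ell$. The \emph{coordinate of level $n$} is $y=\tau^nw$, and $A_n=\tau^{-n}A$. For $n\ge1-d$ and $y\in E$ put
\[
T_n(w)=\tau^{d-1-n}\bigl(H(y)/\rho\bigr)^\ell .
\]
By \eqref{eq:basic} and $\lambda^\ell=\tau^{-d}$, for $n\ge1$ we have
\begin{equation}\label{eq:T}
T_{n-1}(w)=\tau^{d-n}G(y)\quad(y\in R),\qquad
T_n(w)=T_{n-d}(T_{n-1}(w))\quad(y\in\cN).
\end{equation}
So $T_{n-1}$ acts as $G$, from the coordinate of level $n$ to that of level $n-d$.

Let $V=\{|w|<M\tau^{d-1}\}$, which is the disk $|y|<M$ at level $1-d$. For $1-d\le n\le0$ let $U_n=T_n^{-1}(V)$. At level $n$,
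\[
U_n=\{|H(y)|<r_n\},\qquad r_n=\rho(M\tau^n)^{1/\ell}<\lambda^{-1/4}.
\]
Hence $T_n:U_n\to V$ is proper of degree $\ell$, and its only critical point is $y=1$, with critical value $0$.

The set $U_n$ lies in the disk with diameter $[Y(r_n),Y(-r_n)]$. The right endpoint is less than $M-1$ by Lemma~\ref{lem:phi}(d). The left endpoint is $g_0(M\tau^n)/\tau$. By Lemma~\ref{lem:limit}, it tends to $0$ for $n=0$, and exceeds $L/(2\tau)>M/\tau$ for $n<0$. Consequently the $U_n$ have disjoint closures, contained in $V$. The \emph{physical map} is
\[
T:\bigsqcup_{n=1-d}^0U_n\to V,\qquad T|_{U_n}=T_n .
\]
We write $w_t=T^t(w_0)$. An orbit \emph{dies} when it leaves $\bigcup U_n$, and $K(T)$ is the set of points whose orbits never die.

\begin{lemma}\label{lem:iterate}
Let $n\ge1-d$ and $y=\tau^nw\in\cN$. If $T_n(w)\in V$, then $T^{S_n}(w)=T_n(w)$. If $n\ge0$, $y\in R/\tau$ and $T_n(w)\notin V$, then $T^{S_n}(w)$ is undefined.
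\end{lemma}
\begin{proof}
For $n\le0$ the first assertion is the definition of $T$. Let $n\ge1$. Both $y/\tau$ and $G(y)$ belong to $\cN$. The point $T_{n-1}(w)$ lies in $V$: for $n\ge2$ it lies in $A_{n-d}\subset V$, and for $n=1$ it lies in $U_{1-d}$ by \eqref{eq:T}. Now use \eqref{eq:T}, \eqref{eq:S} and induction.

For the second assertion, the case $n=0$ is immediate. If $n\ge1$, the first assertion allows us to apply $T_{n-1},T_{n-d-1},\dots$ until we reach a point $w'$ at a level $n'\le0$. Its coordinate satisfies $0.1<|y'|<3$ by Lemma~\ref{lem:phi}(a). Since $T_{n'}(w')=T_n(w)\notin V$, this point is not in $U_{n'}$. The bound on $|y'|$ excludes the other domains.
\end{proof}

\subsection{Blocks and fresh times}

A \emph{block of level $n\ge1$} of an orbit is a time interval $[t,t+S_{n-1}]$ with $\tau^nw_t\in R$. By Lemma~\ref{lem:iterate}, either the orbit dies during the block, or it arrives at $T_{n-1}(w_t)$. The block is \emph{principal} if $\tau^nw_t\in R^*$; it then ends in $A_{n-d}$. A time at which the orbit is defined is \emph{inherited} if it is the end of a principal block. Otherwise it is \emph{fresh}.

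\begin{lemma}\label{lem:blocks}
Every interior time of a block, at which the orbit is defined, is inherited. Every block starting at such a time ends strictly before the original block.
\end{lemma}
\begin{proof}
We use induction on the level $m+1$ of the block. For $m=0$ there are no interior times. For $m\ge1$, the initial point has coordinate in $R/\tau\subset\cN$ at level $m$. By \eqref{eq:T}, the block is a concatenation of principal blocks of levels $m,m-d,\dots$, followed by one step of $T$. The induction hypothesis covers times interior to these blocks.

Any other interior time is the end of one of them, so it is inherited. The point then lies in some $A_k$, and the remaining length of the original block is $S_k$. A block starting there has a level $n$ with $1\le n\le k$, so its length is $S_{n-1}<S_k$.
\end{proof}

From now on we discard the null set of orbits which meet $\R$ or one of the circles $\partial A_n$. Starting from time $0$, mark times by the following rule. If $t$ is marked and $w_t\in A_n$, the next marked time is $t+S_{n-1}$ when $n\ge1$, and $t+1$ when $n\le0$.

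By Lemma~\ref{lem:blocks}, all unmarked times are inherited. The same lemma shows that no block passes over a marked time, and that a block ending at a marked time must start at the preceding marked time. Therefore:
\begin{equation}\label{eq:rule}
\begin{gathered}
\text{the fresh times are exactly the marked times}\\
\text{which the rule does not reach by a principal block.}
\end{gathered}
\end{equation}

\subsection{Univalent continuation}

Every integer $t\ge1$ is uniquely a sum of numbers $S_k$, $k\ge0$, whose indices differ pairwise by at least $d$. Let $i(t)$ be the least index in this sum. Put $I=[G^2(0),G(0)]\subset(0.1,3)$.

\begin{lemma}\label{lem:postcritical}
For the orbit of $0$, every time $t\ge1$ is inherited, and the coordinate of $T^t(0)$ at level $i(t)+1-d$ belongs to $I$.
\end{lemma}
\begin{proof}
Let $i=i(t)$ and $t'=t-S_i$. Then $t'=0$ or $i(t')\ge i+d$. By induction, the coordinate of $T^{t'}(0)$ at level $i+1$ belongs to $[0,G(0)]$. This interval lies in $R^*$, and $G$ maps it onto $I$. So $[t',t]$ is a principal block, and the assertion follows.
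\end{proof}

Consider the \emph{cell} $\mathcal C$ and the larger rectangle $\Sigma'$ given by
\[
\mathcal C=\{s:e^s\in A,\ |\im s|<\pi\},\qquad
\Sigma'=\{\log(3/\tau)<\re s<\log(\tau/10),\ |\im s|<2\pi\}.
\]
At the top level $n=1-d$, both sets are understood to be intersected with $\{\re s<\log M\}$.

\begin{lemma}\label{lem:branches}
Fix $t\ge1$ and $n\ge1-d$. Up to a null set, the set of $w_0$ for which $t$ is fresh and $w_t\in A_n$ is a finite disjoint union of sets $g(\mathcal C)$. Each $g$ is univalent on $\Sigma'$ and satisfies $T^t(g(s))=\tau^{-n}e^s$.
\end{lemma}
\begin{proof}
The map $T^t$ is proper onto $V$, and its critical values lie on the orbit of $0$. Hence every inverse branch $g$, defined on the upper half of $\mathcal C$, continues to the upper half of $\Sigma'$.

The time $t$ is inherited for $g(s)$ exactly when $t\ge S_{n+d-1}$ and
\[
T^{\,t-S_{n+d-1}}(g(s))=\tau^{-n-d}g_0(e^s).
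\]
This condition is open in $s$, since $R^*$ is open. By the identity theorem, it holds everywhere or nowhere on the branch.

Suppose that $g$ does not continue across a real point $s_0\in\Sigma'$. By properness it has a limit $w_0$ there, and $w_0$ is a critical point of $T^t$. Then $w_j=0$ for some $j<t$. By Lemma~\ref{lem:postcritical}, $e^{s_0}\in I$ and $t$ is inherited for $w_0$. It is then inherited for nearby points, and so on the whole branch.

Thus a fresh branch continues across the real axis, hence to all of $\Sigma'$, and it remains fresh on $\mathcal C$. The same argument applies to branches on the lower half. Finally, $T^{t-1}\circ g$ has the form $s\mapsto\tau^{-n'}Y(ce^{s/\ell})$. This map is injective on $\Sigma'$, so $g$ is injective too.
\end{proof}

\section{The zero-area criterion}

We define a weight $W$ on $A$. If $y\in\cN$, put
\begin{equation}\label{eq:W1}
W(y)=\frac2{dL}\log\frac{\tau^{d-1}|H(y)/\rho|^\ell}{|y|}=2-2\varphi(y)+O(1/d).
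\end{equation}
If the $G$-orbit of $y$ leaves $R^*$, let $J\ge1$ be least with $G^{J-1}(y)\notin R^*$, and put
\begin{equation}\label{eq:W2}
W(y)=2J+\frac2{dL}\log\frac{|G^J(y)|}{|y|}=2J+O(1/d).
\end{equation}
In the remaining case put $W(y)=+\infty$. The error terms follow from \eqref{eq:basic} and Lemma~\ref{lem:limit}. By Lemma~\ref{lem:phi},
\begin{equation}\label{eq:Wlower}
W\ge0\ \text{ off }B,\qquad W\ge-C_\delta\ \text{ on }\{|y-1|\ge\delta\}.
\end{equation}
For a fixed term of the sequence, the negative part of $W$ has only a logarithmic singularity at $1$. Let
\[
\Sigma=\{|\re s|<\log2L,\ |\im s|<2\pi\},\qquad\Sigma_0=\Sigma\cap\{|\im s|<\pi\}.
\]
Then $\Sigma\subset\Sigma'$ and $\log B\subset\Sigma_0\subset\mathcal C$ at every level $n>1-d$.

\begin{theorem}[Zero-area criterion]\label{thm:criterion}
Suppose that every univalent function $g$ on $\Sigma$ satisfies
\begin{equation}\label{eq:cell}
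\int_{\Sigma_0}W(e^s)\,|g'(s)|^2\,dA(s)\ge|g'(0)|^2 .
\end{equation}
Then $\area K(T)=0$.
\end{theorem}
\begin{proof}
In this proof constants may depend on $d$ and $\ell$. Let $\Lambda$ be the logarithm of the radius of $V$. For a fresh time $t$ followed by the fresh time $t'$, define the \emph{gain}
\[
\Gamma(w_t)=\log|w_{t'}|-\log|w_t| .
\]
If the orbit dies first, replace $\log|w_{t'}|$ by $\Lambda$. By \eqref{eq:rule}, the gain depends only on $w_t$.

\emph{The gain and the weight.} We claim that
\begin{equation}\label{eq:gain}
\Gamma(w)\ge\min\bigl\{\tfrac12dL\,W(\tau^nw),\ nL-C\bigr\}\qquad(w\in A_n).
\end{equation}
The rule applies $G$ and lowers the level by $d$, until it uses a non-principal block or reaches a level $n'\le0$. In the first case, either the gain is given by \eqref{eq:W2} or the orbit dies. In the second case, if $\tau^nw\in\cN$ and $T_n(w)\in V$, the gain is given by \eqref{eq:W1}. Otherwise the coordinate at level $n'$ lies outside a fixed neighborhood of the attracting point $1$. The zeros of $T$ are the points with coordinate $1$, so the orbit then dies or lands at a definite distance from $0$. This proves \eqref{eq:gain}.

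\emph{A fixed level.} The cycle $1+t_\pm$ of $G$ lies in $R^*$ and outside $E$. Under the rule, the point of $A_n$ with coordinate $1+t_+$ therefore reaches a point outside $\bigcup\overline{U_j}$. So $A_n$ contains an open set whose points die within a bounded time. An orbit visits this set a bounded number of times. Lemma~\ref{lem:branches} and Koebe's distortion theorem now give, for each $n$,
\begin{equation}\label{eq:finite}
\sum_{t\ge1}\sum_g|g'(0)|^2<\infty,
\end{equation}
where $g$ runs over the branches of that lemma.

The cell is compactly contained in $\Sigma'$. At the top level this is true after removing the points with $|y|\ge M-1$, which die at once and have nonnegative gain. Hence \eqref{eq:finite} has two consequences. Almost every orbit has only finitely many fresh visits to $A_n$. Also, the integral over $w_0\in V$ of the negative parts of the gains at these visits is finite.

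\emph{Deep levels.} The univalent functions on $\Sigma$ with $g(0)=0$ and $g'(0)=1$ form a compact family. On this family the functionals $\int_{\Sigma_0}\min(W,N)|g'|^2\,dA$ are lower semicontinuous, and they increase with $N$. By \eqref{eq:cell}, they are all positive for some $N>0$. Combining this with \eqref{eq:Wlower} and \eqref{eq:gain}, we find $n_0$ such that
\begin{equation}\label{eq:positive}
\int_{\mathcal C}\Gamma(\tau^{-n}e^s)\,|g'(s)|^2\,dA(s)\ge0
\end{equation}
for all $n\ge n_0$ and all branches $g$ of Lemma~\ref{lem:branches}.

\emph{Summation.} For an integer $N\ge0$, let $\Lambda_N(w_0)=\log|w_{t'}|$, where $t'$ is the first fresh time after $N$. If the orbit dies before such a time, let $\Lambda_N(w_0)=\Lambda$. Then
\[
\Lambda_N(w_0)=\log|w_0|+\sum_{t\le N,\ t\text{ fresh}}\Gamma(w_t).
\]
Integrate this over $V$. For each $t$ the negative part of the corresponding term is integrable, by \eqref{eq:gain} and bounded distortion. The term $t=0$ is bounded below. For $t\ge1$, the levels $n\ge n_0$ contribute nonnegative amounts by \eqref{eq:positive}. The finitely many other levels contribute at least $-C$ in total. Thus
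\[
\int_V\Lambda_N\,dA\ge-C\qquad\text{for all }N.
\]
An orbit in $K(T)$ has infinitely many fresh times, because each principal block of the rule lowers the level. Almost every such orbit has finitely many fresh visits to each $A_n$. Hence $\Lambda_N\to-\infty$ almost everywhere on $K(T)$. Since $\Lambda_N\le\Lambda$, Fatou's lemma gives $\area K(T)=0$.
\end{proof}

\part*{Part II. Application in high degree}
\addcontentsline{toc}{part}{Part II. Application in high degree}

\section{Verification of the criterion}

\subsection{A Hardy-type inequality}

\begin{lemma}\label{lem:hardy}
Let $\kappa,\zeta_1>0$. Let $Z$ be holomorphic in $\re\zeta>0$, with $Z(\zeta)=c/\zeta+O(|\zeta|^{-2})$ at infinity in each half-plane $\re\zeta\ge b>0$. Then, for all small $b>0$,
\[
\liminf_{r\to\infty}\int_{\re\zeta>b,\ |\zeta|<r}2(\kappa^2-\re\zeta^2)\,|Z'|^2\,dA
\ge4\pi\kappa\zeta_1|Z(\zeta_1)|^2-\theta(b),
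\]
where $\theta(b)\to0$ as $b\to0$. The same holds if the arc $|\zeta|=r$ is moved by a bounded distance.
\end{lemma}
\begin{proof}
Write $x=\re\zeta$. Fix $p\in(0,\kappa)$, and put
\[
\omega=\zeta+p,\qquad\Psi=\frac{(x-b)^2}{|\omega|^2}.
\]
Differentiation gives $|\omega|^4\nabla^2\Psi=-2\re\omega^2+4(p+b)^2$. Therefore
\[
2(\kappa^2-\re\zeta^2)=|\omega|^4\nabla^2\Psi+4p(x-b)+\bigl[2(\kappa^2-p^2)-4pb-4b^2\bigr].
\]
The bracket is positive for small $b$.

The function $F=|\omega^2Z'|^2$ is subharmonic. Apply Green's formula to $\Psi$ and $F$ on $\{x>b,\ |\omega|<r\}$. Both $\Psi$ and its gradient vanish on $x=b$. On the circular arc, Cauchy's estimates give $F=O(1)$ and $|\nabla F|=O(x^{-2})$, while $\partial_n\Psi=O(r^{-2})$. The boundary terms are thus $O(1/r)$, and
\[
\int F\,\nabla^2\Psi\,dA=\int\Psi\,\nabla^2F\,dA+O(1/r)\ge-O(1/r).
\]
The integrand in the statement is $O(r^{-2})$ near the arc. Moving the arc by a bounded distance therefore changes the integral by $O(1/r)$.

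Finally, $Z$ belongs to the Hardy space $H^2$ of $\{x>b\}$. The Littlewood--Paley identity and the bound for point evaluations in that space give
\[
4p\int_{x>b}(x-b)|Z'|^2\,dA=p\int_\R|Z(b+iy)|^2\,dy\ge4\pi p(\zeta_1-b)|Z(\zeta_1)|^2 .
\]
We may let $p\to\kappa$ as $b\to0$.
\end{proof}

\subsection{The limiting weight}

\begin{lemma}\label{lem:Wlimit}
\begin{enumerate}
\item[(a)] For almost every $|t|<\delta_0$ we have $W(1+t)\ge-2u(t)-C$.
\item[(b)] On $\cB\setminus\{0\}$ we have $W\to2-2\re\Phi$. Almost everywhere else, $\liminf W\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If the $f$-orbit of $t$ stays in $|t|<\delta_0$, then (a) follows from \eqref{eq:W1} and Lemma~\ref{lem:phi}(b). Suppose that it first leaves at $t'=f^j(t)$. Then $u(t')=O(1)$, so $u(t)=-2j+O(1)$ by Lemma~\ref{lem:u}. The definition of $W$ gives $W(1+t)=4j+W(1+t')+o(1)$, and $W(1+t')\ge-C$ by \eqref{eq:Wlower}. This proves (a).

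The first part of (b) is Lemma~\ref{lem:phi}(a). Let $y\notin\cB$. For the terms with $y\notin\cN$ we have $W(y)\ge1$. If $y\in\cN$ for infinitely many terms, the $G_\infty$-orbit of $y$ stays in $|\im y|\le\pi$. Outside a null set, it stays in the open strip and avoids $1$. It then cannot converge to $1$, so $|G_\infty^j(y)-1|>\delta$ for some $\delta>0$ and infinitely many $j$. For each such $j$, Lemma~\ref{lem:phi}(c) gives $\varphi(y)=\varphi(G^j(y))-j\le C_\delta-j$ for late terms. Hence $W(y)\to+\infty$ along the terms with $y\in\cN$.
\end{proof}

\subsection{The inequality}

\begin{proposition}\label{prop:cell}
Inequality \eqref{eq:cell} holds for all sufficiently late terms. Consequently $\area K(T)=0$.
\end{proposition}
\begin{proof}
Suppose that it fails along a subsequence, for functions $g$ with $g(0)=0$ and $g'(0)=1$. The rectangles $\Sigma$ exhaust the strip $|\im s|<2\pi$. We may therefore assume that $g$ converges to a univalent function $g_\infty$ on this strip.

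In the variable $y=e^s$, the measure $|g'|^2dA(s)$ has density $F=|g'(\log y)/y|^2$, which equals $1$ at $y=1$. By Lemmas~\ref{lem:Wlimit}(a) and~\ref{lem:u}(c),
\[
\liminf\int_{|y-1|<\delta}WF\,dA\ge-12\pi-O(\delta).
\]
On the rest of the domain, \eqref{eq:Wlower} permits the use of Fatou's lemma. With Lemma~\ref{lem:Wlimit}(b), we obtain
\begin{equation}\label{eq:fatou}
\liminf\int_{\Sigma_0}W|g'|^2\,dA\ge-12\pi-O(\delta)+\int_{\cB\cap\{|y-1|>\delta\}}(2-2\re\Phi)F_\infty\,dA .
\end{equation}

Up to a null set, $\cB$ is parametrized by two copies of the half-plane $\re\zeta>0$, through $y=\psi_-(\zeta^2)$ and $y=\psi_+(\zeta^2-1)$. Put
\[
Z_-(\zeta)=g_\infty\bigl(\log\psi_-(\zeta^2)\bigr),\qquad
Z_+(\zeta)=g_\infty\bigl(\log\psi_+(\zeta^2-1)\bigr).
\]
The last integrand in \eqref{eq:fatou} becomes $2(\kappa_\pm^2-\re\zeta^2)|Z_\pm'|^2$, with $\kappa_-=1$ and $\kappa_+=\sqrt2$. It is nonnegative on $0<\re\zeta<b$ if $b<1$, so we may discard this strip.

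By \eqref{eq:asymp}, the functions $Z_\pm$ satisfy the hypothesis of Lemma~\ref{lem:hardy}. Moreover, in $\re\zeta\ge b$ the curve $|y-1|=\delta$ lies within a bounded distance of $|\zeta|=\sqrt6/\delta$. Apply the lemma with $\zeta_1=\sqrt2$. By \eqref{eq:values}, $Z_-(\sqrt2)=g_\infty(1-e)$ and $Z_+(\sqrt2)=g_\infty(1)$. Letting $\delta\to0$ and then $b\to0$, we get
\[
\liminf\int_{\Sigma_0}W|g'|^2\,dA\ge4\pi\bigl(\sqrt2\,|g_\infty(1-e)|^2+2|g_\infty(1)|^2-3\bigr).
\]

The function $\tanh(s/8)$ maps the strip onto the unit disk. For real $s$, Koebe's growth theorem therefore gives
\[
|g_\infty(s)|\ge\frac{8\tanh(|s|/8)}{(1+\tanh(|s|/8))^2}=2\bigl(1-e^{-|s|/2}\bigr).
\]
Thus $|g_\infty(1-e)|>1.152$ and $|g_\infty(1)|>0.786$. Since
\[
\sqrt2\,(1.152)^2+2(0.786)^2>3.11,
\]
the lower limit exceeds $0.44\pi>1$. This contradicts the choice of the functions $g$. The last assertion follows from Theorem~\ref{thm:criterion}.
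\end{proof}

\section{Passage to the polynomial}

Let $P=P_{d,\ell}$, with $d\ge3$. We show that a return map of $P$ is quasiconformally conjugate to a lift of $T$.

\subsection{The critical orbit}

Put $c_k=P^{S_k}(0)$. Let $z_k>0$ be the closest precritical points, so that $P^{S_k}(z_k)=0$ and $z_k\downarrow0$. We use the following standard facts on kneading maps \cite{Bruin}. The map $P^{S_k}$ is monotone on $[0,z_k]$. For $k\ge d$ it maps $[0,z_{k-1}]$ monotonically onto the interval between $c_k$ and $c_{k-d}$, which contains $0$, and
\begin{equation}\label{eq:kneading}
|P^{S_k}(z_{k+1})|=z_{k+1-d},\qquad z_{k+1-d}<|c_k|<z_{k-d}.
\end{equation}

Let $J_i$ be the interval between $c_i$ and $c_i'=P^{S_i}(c_{i+d})$. Since $|c_{i+d}|<z_i$, it does not contain $0$, and $c_i$ is its outer endpoint. Induction on $t$, as in Lemma~\ref{lem:postcritical}, gives
\begin{equation}\label{eq:cluster}
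P^t(0)\in J_{i(t)}\qquad(t\ge1).
\end{equation}
For $i\ge2d$, the map $P^{S_{i+1-d}}$ sends $c_i$ to $c_{i+1}$ and $c_i'$ to $c_{i+d+1}$. On $[0,z_{i+2-d}]$ its modulus is at least $z_{i+2-2d}>|c_{i+d+1}|$. Hence
\begin{equation}\label{eq:inner}
z_{i+2-d}<|x|<z_{i-d}\qquad(x\in J_i,\ i\ge2d).
\end{equation}

\subsection{A return map with $d$ branches}

The principal nest of $P$ consists of real-symmetric puzzle pieces, each compactly contained in the preceding one, which shrink to $0$ \cite{KL}. Take consecutive pieces $X'\Supset X$ so small that they miss $J_0,\dots,J_{4d}$. Thus $X$ is the central domain of the first return to $X'$. By \eqref{eq:cluster} and \eqref{eq:inner}, the return time is a cutting time $S_k$, and $c_{k-1}\notin X'$. Put $m=k+d-1$. We claim that
\begin{equation}\label{eq:returns}
P^t(0)\in X\iff i(t)\ge m .
\end{equation}

The map $P^{S_k}$ sends $[0,|c_m|]$ onto the interval between $c_k$ and $c_{k+d}$, which lies in $X'$. So $[-|c_m|,|c_m|]\subset X$, and this proves one implication. For the other, note that $X\cap\R\subset(-z_{k-1},z_{k-1})$, since $0$ is the only critical point of $P^{S_k}$ in $X$. By \eqref{eq:inner}, this excludes $i(t)\le m-2$. If $i(t)=m-1$, then $i(t+S_{k-1})\ge m$, and so $i(t+S_k)=k-d$. Then
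\[
|P^{t+S_k}(0)|>z_{k+2-2d}\ge z_{k-1-d}>|c_{k-1}|,
\]
so $P^t(0)\notin X$. This proves \eqref{eq:returns}.

By \eqref{eq:returns}, a point $P^t(0)\in X$ next returns to $X$ after $S_{m+n}$ steps, where $n=\min(i(t)-m+1-d,0)$. For $1-d\le n<0$, the map $P^{S_{m+n}}$ sends $J_{m+n+d-1}$ monotonically into $X$. Likewise $P^{S_m}$ sends $[0,|c_{m+d-1}|]$ into $X$. Consequently $\omega(0)\cap\overline X$ lies in exactly $d$ first-return domains
\[
X_n\supset J_{m+n+d-1}\quad(1-d\le n<0),\qquad X_0\ni0 .
\]
The orbit of $\partial X$ never returns to $X'$, so these domains have disjoint closures in $X$. Let $F:\bigsqcup X_n\to X$ be the restricted return map. Shrinking $X$ slightly, we may assume that all boundaries are smooth. This does not change the filled set $K(F)$.

Let $e_n$ be the sign of $c_{m+n}$, so that $e_n=-e_{n-d}$. The map $F$ has the following real combinatorics.
\begin{enumerate}
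\item[(i)] The branch on $X_0$ has degree $\ell$, and the others are univalent. For $n<0$, the interval $X_n\cap\R$ has sign $e_{n+d-1}$. Among the intervals on one side of $0$, a smaller index means a greater distance from $0$.
\item[(ii)] On $X_n\cap\R$, the function $e_nF$ decreases as $|z|$ increases.
\item[(iii)] The point $F^t(0)$ has sign $e_{i(t)}$ and lies in $X_n$, where $n=\min(i(t)+1-d,0)$.
\end{enumerate}
For (iii), observe that the $t$-th return time is obtained from the expansion of $t$ by adding $m$ to every index.

\subsection{Rigidity and conclusion}

Put $\alpha=\lambda^{1/d}$ and
\[
\Theta_n(z)=e_n\,\alpha^{n+1-d}\rho^{-1}H(\tau^nz^\ell).
\]
Then $\Theta_n(z)^\ell=T_n(z^\ell)$. Also $\Theta_n=\Theta_{n-d}\circ\Theta_{n-1}$ when $\tau^nz^\ell\in\cN$, by \eqref{eq:basic} and $e_n=-e_{n-d}$. Let $\widetilde U_0=\{z:z^\ell\in U_0\}$. For $1-d\le n<0$, let $\widetilde U_n$ be the component of $\{z:z^\ell\in U_n\}$ which meets the real half-line of sign $e_{n+d-1}$. Define $D=\Theta_n$ on $\widetilde U_n$. This is a generalized polynomial-like map onto the disk $\{z:z^\ell\in V\}$, and Proposition~\ref{prop:cell} gives
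\[
\area K(D)=0 .
\]

Properties (i) and (ii) hold for $D$ by construction. Property (iii) follows from Lemma~\ref{lem:postcritical} by induction on $t$. Indeed, if it holds before time $t$, the orbit has stayed in the chosen components. With $i=i(t)$ we then have $D^t(0)=\Theta_i(D^{t-S_i}(0))$. This number has sign $e_i$, because $H$ is positive on $[0,G(0)/\tau]$.

We now use the rigidity theorem for complex box mappings \cite{KS,CDKS}, in the case of finitely many branches. It states that two non-renormalizable generalized polynomial-like maps with smooth boundaries are quasiconformally conjugate, provided that they are combinatorially equivalent with respect to a quasiconformal homeomorphism which conjugates them on the boundaries of their domains.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (i) and (ii), there is a real-symmetric quasiconformal homeomorphism, increasing on $\R$, which matches the ranges and domains of $F$ and $D$ and conjugates the two maps on the boundaries. By (iii), the critical itineraries agree, including the side of $0$. So $F$ and $D$ are combinatorially equivalent. The map $F$ is not renormalizable, since $P$ is not, and hence neither is $D$. They are therefore quasiconformally conjugate, and $\area K(F)=0$.

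Almost every point of $J(P)$ converges to the postcritical set \cite[Theorem 3.9]{McM}. Since $\omega(0)$ is minimal, such an orbit accumulates at $0$ and enters $X$ infinitely often. As $\omega(0)\cap\overline X\subset\bigcup X_n$, all its late visits to $X$ lie in the domain of $F$. Some iterate of the point therefore belongs to $K(F)$. Thus $J(P)$ is contained in the union of a null set and the sets $P^{-j}(K(F))$, $j\ge0$, and so it has zero area.

This holds for all late terms of every sequence with $d\to\infty$ and $\lambda\to1$. Hence there are $d_0$ and $\lambda_0<1$ such that it holds whenever $d\ge d_0$ and $\lambda>\lambda_0$. Lemma~\ref{lem:lambda} completes the proof.
\end{proof}

\begin{remark}[The classical Fibonacci map]
We used large $d$ to obtain $\tau\to\infty$. This identifies the limit of $G$ and removes the boundary circles of $A$ from \eqref{eq:fatou}. For $d=2$ and large $\ell$, the ratio $\tau$ stays bounded. Only part of each petal is then available, and Lemma~\ref{lem:hardy} alone does not compensate for the term $-12\pi$. We expect that the Fibonacci Julia sets of high degree also have zero area, but this is not proved here.
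\end{remark}

\end{document}
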